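\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{cit}[theorem]{Citation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\operatorname{F}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\PL}{\operatorname{PL}_+}
\newcommand{\Nov}{\widehat{\Z G}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[$\Sigma$-invariants of piecewise linear groups]{On the $\Sigma$-invariants of piecewise linear groups and Bieri--Strebel groups}
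\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the higher $\Sigma$-invariants, in every degree in which they are defined, of all irreducible groups of piecewise linear homeomorphisms of $[0,1]$ with independent endpoint characters. This extends Zaremsky's computation for the generalized Thompson groups $F_n$, covers every Bieri--Strebel group on a compact interval, and proves a conjecture of Spahn and Zaremsky. The proof uses commutation and Novikov homology.

We also determine when the integer $n$ in $F_n$ may be replaced by a real number $\lambda>1$: the resulting group is finitely presented if and only if it is of type $\F_\infty$, if and only if $\lambda$ is a Perron number.
\end{abstract}

\maketitle

\section*{Introduction}

The invariants $\Sigma^m(G)$ of Bieri, Neumann, Strebel and Renz are subsets of the sphere $S(G)$ of characters $G\to\R$. They are defined when $G$ is of type $\F_m$, that is, has a classifying space with finite $m$-skeleton, and they decide which subgroups containing $[G,G]$ are again of type $\F_m$. The first invariant is known for many classes of groups, but the higher ones for few.

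Piecewise linear groups illustrate the gap. Let $\PL[0,1]$ be the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints. A subgroup $G$ has the \emph{endpoint characters} $\chi_0(g)=\log g'(0)$ and $\chi_1(g)=\log g'(1)$. We call $G$ \emph{irreducible} if it has no global fixed point in $(0,1)$, and we call $\chi_0,\chi_1$ \emph{independent} if $\ker\chi_0\cdot\ker\chi_1$ has finite index in $G$. Bieri, Neumann and Strebel \cite[Theorem~8.1]{BNS} proved that $\Sigma^1(G)=S(G)\setminus\{[\chi_0],[\chi_1]\}$ whenever $G$ is finitely generated and irreducible and this index is $1$.

The main examples are the \emph{Bieri--Strebel groups} $G(I;A,P)$ of homeomorphisms of an interval $I$ with slopes in a group $P$ and breakpoints in a $\Z P$-module $A\subseteq\R$ \cite{BS}. They include
\[
F_\lambda=G([0,1];\Z[\lambda^{\pm1}],\gen{\lambda})\qquad(\lambda>1),
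\]
which for an integer $\lambda=n$ is the generalized Thompson group $F_n=F_{n,\infty}$. They also include the \emph{Stein groups} \cite{Stein}, where $P$ is generated by integers $n_1,\dots,n_k$ and $A=\Z[1/n_1\cdots n_k]$.

In higher degrees these groups have been treated one family at a time. Bieri, Geoghegan and Kochloukova \cite{BGK} handled $F_2$, Kochloukova \cite{Koch12} computed $\Sigma^2(F_n)$, and Zaremsky \cite{Zar} proved that $\Sigma^m(F_n)=\Sigma^2(F_n)$ for all $m,n\ge2$. Later Spahn and Zaremsky \cite{SZ} handled the Stein groups with $P=\gen{2,n}$, and Molyneux, Nucinkis and Santos Rego \cite{MNS} handled $F_\lambda$ for the golden ratio. Spahn and Zaremsky conjectured that the same answer holds for all Stein groups, and asked whether $\Sigma^2=\Sigma^\infty$ for every Bieri--Strebel group of type $\F_\infty$.

Our main result is that the hypotheses of the theorem on $\Sigma^1$ suffice in every degree.

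\begin{thmA}
Let $G\le\PL[0,1]$ be irreducible with independent endpoint characters, and let $m\ge2$. If $G$ is of type $\F_m$, then
\[
\Sigma^m(G)=S(G)\setminus\{[a\chi_0+b\chi_1]\mid a,b\ge0,\ a+b>0\}.
\]
If $G$ is of type $\FP_m$, the same formula holds for $\Sigma^m(G;\Z)$.
\end{thmA}

Every Bieri--Strebel group on a compact interval with endpoints in $A$ is irreducible with independent endpoint characters (Observation~\ref{obs:BS}). So the conjecture of Spahn and Zaremsky is true, and for these intervals their question has a positive answer. Theorem~A also covers, for example, the minimal closed subgroups of $F_2$ that Golan \cite{Golan} shows to be of type $\F_\infty$. Citation~\ref{cit:basic} below gives the following consequence.

\begin{corollary*}
Let $G$ be as in Theorem~A and of type $\F_m$. A subgroup of $G$ that contains $[G,G]$ and is of type $\FP_2$ is of type $\F_m$. \qed
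\end{corollary*}

The earlier computations use an explicit basis of characters, together with a cube complex or with subgroups known to be of type $\F_\infty$. None of these is available in our generality. We rely instead on one commutation property, isolated in Theorem~\ref{thm:criterion}.

Neither the independence nor the compactness of the interval can be dropped. In particular, on the half-line the question of Spahn and Zaremsky has a negative answer: for each $k$ there is a Bieri--Strebel group of type $\F_\infty$ with $\Sigma^1\supsetneq\Sigma^2\supsetneq\dots\supsetneq\Sigma^k$ (Proposition~\ref{prop:halfline}).

\medskip

It remains to ask which Bieri--Strebel groups have higher invariants at all. Type $\F_\infty$ was proved for $F_n$ by Brown \cite{Brown}, for the Stein groups by Stein \cite{Stein}, and for certain quadratic $\lambda$ by Cleary \cite{Cle95,Cle00}. The tree pairs behind these proofs do not exist in general; see \cite{Mol}. Burillo and Felipe \cite{BF} proved that $F_{3/2}$ is finitely generated and left its finite presentability open. We settle the matter for every cyclic slope group. A \emph{Perron number} is a real algebraic integer $\lambda>1$ whose other conjugates have modulus less than $\lambda$. We say that $A$ has \emph{rank one} if it spans a one-dimensional $\Q(\lambda)$-vector space.

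\begin{thmB}
Let $\lambda>1$, let $A\subseteq\R$ be a non-zero $\Z[\lambda^{\pm1}]$-module, and let $I$ be a compact interval with endpoints in $A$. The following are equivalent.
\begin{enumerate}
\item $G(I;A,\gen\lambda)$ is finitely presented.
\item $G(I;A,\gen\lambda)$ is of type $\F_\infty$.
\item $\lambda$ is a Perron number, and $A$ is a finitely generated module of rank one.
\end{enumerate}
\end{thmB}

Thus $\Sigma^2(F_\lambda)$ is defined exactly for Perron $\lambda$, and then $\Sigma^m(F_\lambda)=\Sigma^2(F_\lambda)$ for all $m\ge2$. The groups $F_{3/2}$ and $F_{\sqrt2}$ are not finitely presented. For non-cyclic $P$ we prove a necessary condition for finite presentability (Proposition~\ref{prop:cone}) and a sufficient condition for type $\F_\infty$ (Theorem~\ref{thm:Finfty}), but not a full classification.

\medskip

Sections~\ref{sec:setup} and~\ref{sec:groups} introduce the invariants and the groups. Section~\ref{sec:criterion} contains the commutation criterion, and Section~\ref{sec:A} deduces Theorem~A. Sections~\ref{sec:cones} and~\ref{sec:paths} prove the two directions of Theorem~B. The counterexamples are in Section~\ref{sec:examples}.

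\section{Background on the invariants}\label{sec:setup}

Groups act on the left, and homeomorphisms are composed as functions. The sphere $S(G)$ consists of the non-zero homomorphisms $\chi\colon G\to\R$ up to positive scaling.

\begin{definition}[$\Sigma$-invariants]\label{def:sigma}
Let $G$ be of type $\F_m$ and let $[\chi]\in S(G)$. Let $G$ act cocompactly on an $(m-1)$-connected CW complex $X$, with cell stabilizers that are of type $\F_\infty$ and lie in $\ker\chi$. Choose $h\colon X\to\R$ with $h(gx)=\chi(g)+h(x)$, and let $X^{r\le h}$ be the largest subcomplex whose vertices have height $h\ge r$. Then $[\chi]\in\Sigma^m(G)$ if for every $r$ there is $s\le r$ such that $X^{r\le h}\to X^{s\le h}$ is trivial on $\pi_k$ for all $k<m$.
\end{definition}

The choices do not matter; see \cite[Definition~8.1]{Bux}. For a Cayley complex we take $h=\chi$ on vertices. For $G$ of type $\FP_m$, the homological invariant $\Sigma^m(G;\Z)$ consists of those $[\chi]$ for which $\Z$ is of type $\FP_m$ as a left module over the monoid ring of $\{g\mid\chi(g)\ge0\}$. Both sequences of invariants decrease with $m$.

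\begin{cit}\cite{BR,Renz}\label{cit:basic}
\begin{enumerate}
\item $\Sigma^1(G)=\Sigma^1(G;\Z)$. If $G$ is of type $\F_m$ with $m\ge2$, then $\Sigma^m(G)=\Sigma^2(G)\cap\Sigma^m(G;\Z)$.
\item Let $G$ be of type $\FP_2$. Over any finite generating set it has a Cayley complex $X$ with finitely many relators and $H_1(X)=0$. If $[\chi]\in\Sigma^2(G;\Z)$, then $H_1(X^{0\le\chi})\to H_1(X^{s\le\chi})$ is zero for some $s\le0$.
\item Let $G$ be of type $\F_m$ and $[G,G]\le H\le G$. Then $H$ is of type $\F_m$ if and only if $\Sigma^m(G)$ contains every $[\chi]$ with $\chi(H)=0$. The same holds for $\FP_m$ and $\Sigma^m(G;\Z)$.
\end{enumerate}
\end{cit}

The \emph{Novikov ring} $\Nov$ of $\chi$ consists of the formal sums $\sum n_gg$ whose support meets each set $\{g\mid\chi(g)\le r\}$ in a finite set. We regard it as a right $G$-module.

\begin{cit}\cite{Sik}, \cite[Theorem~5.3]{Fisher}\label{cit:sikorav}
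Let $G$ be of type $\FP_m$. Then $[\chi]\in\Sigma^m(G;\Z)$ if and only if $H_i(G;\Nov)=0$ for all $i\le m$.
\end{cit}

\section{The groups and their characters}\label{sec:groups}

\begin{observation}\label{obs:dynamics}
Let $G\le\PL[0,1]$ be finitely generated and irreducible, with independent endpoint characters.
\begin{enumerate}
\item Every orbit in $(0,1)$ accumulates at both $0$ and $1$.
\item $\chi_1(\ker\chi_0)\ne0$ and $\chi_0(\ker\chi_1)\ne0$.
\item $[G,G]$ is non-trivial, and each of its elements is the identity near $0$ and $1$.
\end{enumerate}
\end{observation}

\begin{proof}
The infimum and supremum of an orbit are global fixed points, which gives (1). If $\chi_i=0$, then the finitely many generators are all the identity near the endpoint $i$, contradicting irreducibility. So independence gives (2). If $G$ were abelian, the infimum of the support of a non-trivial element of $\ker\chi_0$ would be a global fixed point in $(0,1)$. Finally $[G,G]\le\ker\chi_0\cap\ker\chi_1$.
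\end{proof}

Now let $P\le\R_{>0}$ be non-trivial and let $A\subseteq\R$ be a non-zero $\Z P$-module. An \emph{$(A,P)$-map} is an increasing piecewise linear homeomorphism between compact intervals with endpoints in $A$, having slopes in $P$ and finitely many breakpoints, all in $A$. We write $G[a,b]=G([a,b];A,P)$ for the group of $(A,P)$-maps from $[a,b]$ to itself. Let $\Gamma=A\rtimes P$ be the group of affine maps $x\mapsto px+a$. Let $A_0\le A$ be generated by the elements $(p-1)a$ with $p\in P$ and $a\in A$. It is dense in $\R$.

\begin{cit}\cite[Chapters~A and~B]{BS}\label{cit:BS}
\begin{enumerate}
\item There is an $(A,P)$-map $[a,b]\to[a',b']$ if and only if $b-a\equiv b'-a'\pmod{A_0}$.
\item If one group $G[a,b]$ is finitely generated, then all of them are, and $A/A_0$ is finite.
\end{enumerate}
\end{cit}

\begin{observation}\label{obs:BS}
After rescaling $[0,b]$ to $[0,1]$, the group $G[0,b]$ is irreducible and equals $\ker\chi_0\cdot\ker\chi_1$.
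\end{observation}

\begin{proof}
Given $x\in(0,b)$, choose $y<x<y'$ in $A\cap(0,b)$ with $y'-y\in A_0$. Some element takes $y$ to $y'$, and so moves $x$. Given $p\in P$, choose $x,y\in A\cap(0,b)$ with $x,px<y$. Gluing the linear map $[0,x]\to[0,px]$, an $(A,P)$-map $[x,y]\to[px,y]$ and the identity of $[y,b]$ gives an element of $\ker\chi_1$ with initial slope $p$.
\end{proof}

\section{A commutation criterion}\label{sec:criterion}

A character that is non-zero on the center lies in every $\Sigma^m$ that is defined \cite{MMV}. The criterion below asks only for a sequence of elements that is eventually central on the commutator subgroup. Commuting conjugates play a similar role in bounded cohomology; see \cite{FFL}.

\begin{theorem}\label{thm:criterion}
Let $G$ be a group, $N=[G,G]$, and $\chi$ a character. Suppose that $t\in G$ and $w\in tN$ satisfy $\chi(t)>0$, and that each element of $N$ commutes with $w_j=t^jwt^{-j}$ for all sufficiently large $j$. Then $[\chi]\in\Sigma^m(G;\Z)$ whenever $G$ is of type $\FP_m$, and $[\chi]\in\Sigma^m(G)$ whenever $G$ is of type $\F_m$.
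\end{theorem}

We keep these hypotheses throughout the section. Every $w_j$ lies in $tN$, and every finitely generated subgroup of $N$ is centralized by all but finitely many $w_j$. By Citations~\ref{cit:basic}(1) and~\ref{cit:sikorav}, the theorem follows from Propositions~\ref{prop:novikov} and~\ref{prop:sigma2}. Both use the next lemma, which abstracts the familiar description of $F_2$ as an ascending HNN-extension.

\begin{lemma}[Ascending subgroups]\label{lem:ascending}
Let $u\in tN$, let $\Phi\subseteq N$ be finite, and let $j_0\in\N$. There is a finitely generated subgroup $H\le N$ with
\[
\Phi\subseteq H,\qquad u^{-1}Hu\le H,\qquad H\le\gen{\Phi,\,u,\,w_j\ (j\ge j_0)}.
\]
If $u^{-1}v\in H$, then $u^{-k}v^k\in H$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Since $t^{-1}u\in N$, there is $i\ge j_0$ such that $uw_ju^{-1}=tw_jt^{-1}=w_{j+1}$ for all $j\ge i$. Put $n_j=u^{-1}w_j\in N$. Choose $l>i$ such that $w_l$ commutes with $\Phi\cup\{n_i\}$, and let $H=\gen{\Phi,n_i,\dots,n_l}$. For $i<j\le l$ we have $u^{-1}n_ju=n_{j-1}$. For $x\in\Phi\cup\{n_i\}$ we have $u^{-1}xu=n_lxn_l^{-1}$. Hence $u^{-1}Hu\le H$. The last claim follows by induction from $u^{-k-1}v^{k+1}=u^{-1}(u^{-k}v^k)u\cdot u^{-1}v$.
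\end{proof}

\begin{proposition}\label{prop:novikov}
$H_i(G;\Nov)=0$ for all $i$.
\end{proposition}

\begin{proof}
For $H\le N$ let $C_*(H)$ be the bar complex of $H$ with coefficients in $\Nov$. The group $G$ acts on $C_*(N)$ by
\[
(\xi\otimes[h_1|\cdots|h_q])g=\xi g\otimes[g^{-1}h_1g|\cdots|g^{-1}h_qg],
\]
and $N$ acts trivially on the homology. A Novikov series supported in the centralizer $Z(H)$ of $H$ in $G$ acts on $C_*(H)$ as a chain map, by right multiplication on the coefficients. For a single element of $Z(H)$ the two actions agree.

We claim that $1-t$ is bijective on $H_q(N;\Nov)$. Let $c$ be a $q$-cycle. It lies in $C_q(H)$ for a finitely generated $H\le N$. Choose $j_0$ with $w_j\in Z(H)$ for all $j\ge j_0$, and put $u=w_{j_0}$ and $\sigma_u=\sum_{k\ge0}u^k\in\Nov$. Then $c=(c\sigma_u)(1-u)$, and $u$ acts on homology as $t$ does. So $1-t$ is surjective.

For injectivity, suppose that the cycle $c'=c(1-u)\in C_q(H)$ bounds in $C_*(N)$. Then it bounds in $C_*(H')$ for a finitely generated $H'$ with $H\le H'\le N$. Choose $j\ge j_0$ such that $v=w_j$ centralizes $H'$. Then $c'\sigma_v$ bounds, whereas $c'\sigma_u=c$. Lemma~\ref{lem:ascending}, applied with $\Phi=\{u^{-1}v\}$, gives a subgroup $L\le N\cap Z(H)$, generated by a finite set $Y$, that contains $u^{-k}v^k$ for all $k\ge0$. Therefore
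\[
u^k-v^k=u^k(1-u^{-k}v^k)=\sum_{y\in Y}u^k\nu_{k,y}(1-y)\qquad\text{for some }\nu_{k,y}\in\Z L.
\]
As $\chi(L)=0$, each $\xi_y=\sum_{k\ge0}u^k\nu_{k,y}$ is a Novikov series supported in $Z(H)$. Hence $c'\xi_y$ is a cycle, and
\[
c-c'\sigma_v=\sum_{y\in Y}(c'\xi_y)(1-y).
\]
The right side bounds because $Y\subseteq N$. So $c$ bounds, which proves the claim.

Since $tN$ is central in $G/N$, the endomorphism $1-t$ of the coefficients induces zero on $H_p(G/N;H_q(N;\Nov))$. By the claim it also induces a bijection. So these groups vanish, and the Lyndon--Hochschild--Serre spectral sequence finishes the proof.
\end{proof}

The homotopical step pushes disks upward along $t$, in the manner of Renz \cite{Renz}.

\begin{proposition}\label{prop:sigma2}
If $G$ is finitely presented, then $[\chi]\in\Sigma^2(G)$.
\end{proposition}

\begin{proof}
Let $S$ be a finite generating set. Lemma~\ref{lem:ascending} gives a subgroup $H\le N$, generated by a finite set $Y$, that satisfies $t^{-1}Ht\le H$ and contains $t^{-1}sts^{-1}$ for all $s\in S$. For each $x$ in the alphabet $S\sqcup Y\sqcup\{t\}$ choose a word $\phi(x)$ representing $t^{-1}xt$, as follows: $\phi(t)=t$, each $\phi(y)$ is a word in $Y^{\pm1}$, and each $\phi(s)$ is a word in $Y^{\pm1}$ followed by $s$. Take a finite presentation on this alphabet that includes the relations $t^{-1}xt=\phi(x)$, and let $X$ be its Cayley complex.

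The substitution $\phi$ defines an equivariant map $X^{(1)}\to X^{(1)}$ with $g\mapsto gt$ on vertices. Since $\chi(Y)=0$, it raises the minimal height of a path by $\chi(t)$. Any loop $\gamma$ in $X^{0\le\chi}$ is freely homotopic to $\phi(\gamma)$ within $X^{0\le\chi}$, across the cells of the relations $t^{-1}xt=\phi(x)$.

We claim that for each defining relator $r$ there is a constant $C_r$ such that, for every $k$, the loop at $1$ labeled $\phi^k(r)$ bounds a disk of height at least $-C_r$. Deleting the letters in $Y^{\pm1}$ from $\phi^k(r)$ leaves a word that does not depend on $k$. Let $p_0=1,p_1,\dots,p_n$ be the elements represented by its prefixes, and let $L\le N$ be the finitely generated group generated by the $p_iHp_i^{-1}$. All our loops lie in the subgraph $\Theta$ spanned by $\bigcup_iLp_i$, on which $L$ acts freely and cocompactly. Choose $z=w_j$ centralizing $L$. The inclusion $\Theta\to X$ and the map $x\mapsto zx$ are both $L$-equivariant, so they are joined by an $L$-equivariant homotopy in the simply connected complex $X$. Since $\chi(L)=0$, this homotopy has height at least $-C_r$ for some $C_r\ge0$. Its translates by $z,z^2,\dots$ are higher still. So any loop $\delta$ in $\Theta$ is homotopic to $z^l\delta$ at height at least $-C_r$. For large $l$ the loop $z^l\delta$ bounds a disk of positive height, and the claim follows.

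Now let $\gamma$ be a loop in $X^{0\le\chi}$, and fill it with a van Kampen diagram in $X$. By the claim, $\phi^k$ of the boundary of a $2$-cell based at $g$ bounds a disk of height at least $\chi(g)+k\chi(t)-\max_rC_r$. So for large $k$ the loop $\phi^k(\gamma)$, and hence $\gamma$, is null-homotopic in $X^{0\le\chi}$. The required condition on $\pi_0$ is $[\chi]\in\Sigma^1(G)$, which follows from Proposition~\ref{prop:novikov}.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

In this section $G\le\PL[0,1]$ is finitely generated and irreducible, with independent endpoint characters. Let $\mathcal C=\{a\chi_0+b\chi_1\mid a,b\ge0\}$.

\begin{lemma}[Choosing $t$]\label{lem:t}
If $\chi\notin\mathcal C$, then there is $t\in G$ with $\chi(t)>0$ such that either $\chi_0(t)=0>\chi_1(t)$ or $\chi_1(t)=0>\chi_0(t)$.
\end{lemma}

\begin{proof}
Suppose not. Fix $u\in\ker\chi_0$ with $\chi_1(u)<0$, and put $b=\chi(u)/\chi_1(u)\ge0$. Assume some $g\in\ker\chi_0$ has $\chi(g)>b\chi_1(g)$. Choose integers $k_n$ such that the numbers $\chi_1(g^nu^{k_n})$ are negative and bounded. Then
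\[
\chi(g^nu^{k_n})=n\bigl(\chi(g)-b\chi_1(g)\bigr)+b\chi_1(g^nu^{k_n})
\]
is positive for large $n$, a contradiction. Applying this to $g$ and $g^{-1}$ shows that $\chi=b\chi_1$ on $\ker\chi_0$. Likewise $\chi=a\chi_0$ on $\ker\chi_1$ for some $a\ge0$. So $\chi-a\chi_0-b\chi_1$ vanishes on a subgroup of finite index, and $\chi\in\mathcal C$.
\end{proof}

\begin{proposition}\label{prop:positive}
Every $\chi\notin\mathcal C$ satisfies the hypotheses of Theorem~\ref{thm:criterion}.
\end{proposition}

\begin{proof}
Take $t$ from Lemma~\ref{lem:t}. By symmetry we may assume $\chi_0(t)=0>\chi_1(t)$. Then $t$ is the identity on some $[0,x]$ with $x>0$, and $t(y)>y$ for all $y$ in some $[c,1)$. Choose $g\in G$ with $g(x)>c$, and put $w=gtg^{-1}\in t[G,G]$. The element $t^jwt^{-j}$ is supported in $[t^jg(x),1]$, and $t^jg(x)\to1$. Each element of $[G,G]$ is the identity near $1$, so it commutes with $t^jwt^{-j}$ for large $j$.
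\end{proof}

For finitely presented $G$, the homotopical form of the next result also follows from \cite[Theorem~8.1]{BNS} and Kochloukova's convexity theorem \cite[Theorem~A1]{Koch02}. We give a direct homological proof.

\begin{proposition}\label{prop:negative}
If $G$ is of type $\FP_2$ and $0\ne\chi=a\chi_0+b\chi_1\in\mathcal C$, then $[\chi]\notin\Sigma^2(G;\Z)$.
\end{proposition}

\begin{proof}
Choose $u\in\ker\chi_0$ with $\chi_1(u)>0$ and $v\in\ker\chi_1$ with $\chi_0(v)>0$. Let $X$ be as in Citation~\ref{cit:basic}(2), over a symmetric generating set containing $u$ and $v$. Choose $0<\delta<1/2$ such that every generator is affine on $[0,\delta]$ and on $[1-\delta,1]$.

Fix $D\ge0$, and put $\varepsilon=\delta e^{-D}$, $U=X^{-D\le\chi_0}$ and $V=X^{-D\le\chi_1}$. Let $\alpha(g)=1$ if $g^{-1}$ is affine on $[0,\varepsilon]$, and let $\alpha(g)=0$ otherwise. If $g\in U$ and $\alpha(g)=1$, then $g^{-1}[0,\varepsilon]\subseteq[0,\delta]$, so $\alpha(gs)=1$ for every generator $s$. Hence $\alpha$ is constant on components of $U$. The analogous function $\beta$, defined using $[1-\varepsilon,1]$, is constant on components of $V$.

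By Observation~\ref{obs:dynamics} there are non-trivial $f,f'\in[G,G]$ supported in $(0,\varepsilon)$ and $(1-\varepsilon,1)$ respectively. We have $\alpha(1)=\beta(1)=1$ and $\alpha(f)=\beta(f')=\alpha(ff')=0$. So for every $D$ there are vertices of height $0$ that are not connected in $U$, and likewise in $V$. This shows that $[\chi_0],[\chi_1]\notin\Sigma^1(G)$, and we may assume $a,b>0$.

Let $s\le0$. Every vertex of $X^{s\le\chi}$ has $\chi_0\ge s/(a+b)$ or $\chi_1\ge s/(a+b)$, and $\chi_0,\chi_1$ vary boundedly on cells. So we can take $D$ large enough that $X^{s\le\chi}\subseteq U\cup V$. Let $\omega$ be a word for $f$. Since $u$ commutes with $f$, the word $u^n\omega u^{-n}$ labels a path $\gamma$ from $1$ to $f$. For large $n$, both $\chi_1$ and $\chi$ are non-negative along $\gamma$. Using $v$ we similarly get a path $\gamma'$ from $1$ to $f'$ along which $\chi_0$ and $\chi$ are non-negative. As $ff'=f'f$, the chain
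\[
(\gamma-f'\gamma)+(f\gamma'-\gamma')
\]
is a cycle in $X^{0\le\chi}$, with its first summand in $V$ and its second in $U$. The Mayer--Vietoris map $H_1(U\cup V)\to H_0(U\cap V)$ sends it to $\pm([f]-[1]-[ff']+[f'])$. The function $\alpha\beta$ is constant on components of $U\cap V$, and it takes the value $\mp1$ on this class. So the cycle does not bound in $X^{s\le\chi}$, and Citation~\ref{cit:basic}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Characters outside $\mathcal C$ lie in the invariants by Proposition~\ref{prop:positive} and Theorem~\ref{thm:criterion}. Non-zero characters in $\mathcal C$ lie outside $\Sigma^2(G;\Z)$ by Proposition~\ref{prop:negative}, and this set contains both $\Sigma^m(G;\Z)$ and $\Sigma^m(G)$.
\end{proof}

\section{Positive cones and finite presentability}\label{sec:cones}

A finite presentation of $G[0,b]$ records only finitely many inequalities between points of $A$. We show that these must generate the whole order on $A$.

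\begin{proposition}\label{prop:cone}
If $G=G[0,b]$ is finitely presented, then the additive monoid $A_{\ge0}$ is generated by finitely many $P$-orbits.
\end{proposition}

\begin{proof}
Put $A^\circ=A\cap(0,b)$. By Citation~\ref{cit:BS}, $G$ has finitely many orbits on $A^\circ\times A^\circ$, and the stabilizer $G[0,z]\times G[z,b]$ of each $z\in A^\circ$ is finitely generated. Fix a finite symmetric generating set $Y_0$. Choose a finite set $Z\subseteq A^\circ$ that contains the breakpoints of the elements of $Y_0$, such that $Z\times Z$ meets every orbit on $A^\circ\times A^\circ$. Enlarge $Y_0$ to a finite symmetric set $Y$ that contains generators for the stabilizer of each $z\in Z$, and an element taking $z$ to $z'$ whenever $z,z'\in Z$ lie in the same orbit. Fix a finite monoid presentation of $G$ on $Y$, with relations of the form $s_n\cdots s_1=1$.

Let $E_0$ consist of $0$, $b$, the points of $Z$ and the breakpoints of the elements of $Y$. For a relator $r=s_n\cdots s_1$ put $g_i=s_i\cdots s_1$ and $E_r=\bigcup_{i=0}^ng_i^{-1}E_0$. Let $E$ be the union of $E_0$, the sets $sE_0$ for $s\in Y$, and all the sets $g_iE_r$. Let $U\subseteq A_{\ge0}$ be the monoid generated by the $P$-orbits of the positive differences of points of the finite set $E$. We will show that $U=A_{\ge0}$.

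\emph{A deformed action.} For $a,c\in A$ put $J(a,c)=(a+U)\setminus(c+U)$. Every $\gamma\in\Gamma$ maps $J(a,c)$ onto $J(\gamma a,\gamma c)$. For $a_0<\dots<a_k$ in $E$ the sets $a_i+U$ decrease, so $J(a_0,a_k)$ is the disjoint union of the $J(a_{i-1},a_i)$. Hence each $s\in Y$ defines a permutation $\tilde s$ of $J(0,b)$: for consecutive $a<c$ in $E_0$, it acts on $J(a,c)$ by the element of $\Gamma$ that agrees with $s$ on $[a,c]$. The same description of $\tilde s$ then holds on $J(a,c)$ for any $a<c$ in $E$ such that $s$ is affine on $[a,c]$.

If $a<c$ are consecutive in $E_r$, then $s_i$ is affine on $[g_{i-1}a,g_{i-1}c]$, and these endpoints lie in $E$. So $\tilde s_n\cdots\tilde s_1$ acts on $J(a,c)$ by the same affine map as $r$ does on $[a,c]$, namely the identity. Thus $s\mapsto\tilde s$ extends to an action $*$ of $G$ on $J(0,b)$.

\emph{Comparing the actions.} For $s\in Y$ and $z\in Z$ we have $s*z=sz$ and $s*J(z,b)=J(sz,b)$. By the choice of $Y$, the formulas
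\[
\iota(gz)=g*z,\qquad J_{gz}=g*J(z,b)\qquad(g\in G,\ z\in Z)
\]
therefore define an equivariant map $\iota\colon A^\circ\to J(0,b)$ and an equivariant family of subsets $J_y$, $y\in A^\circ$. The equivalence
\[
\iota(y)\in J_{y'}\iff y'\le y
\]
holds for $y,y'\in Z$, and hence by equivariance for all $y,y'\in A^\circ$.

Given $y\in A^\circ$, let $a<c$ be the consecutive points of $Z\cup\{0,b\}$ with $a\le y<c$. The equivalence gives $\iota(y)\in J(a,c)$. Each $s\in Y_0$ is affine on $[a,c]$. So if $\iota(y)=y$, then $\iota(sy)=s*y=sy$. Since $\iota$ fixes $Z$, it follows that $\iota$ fixes all of $A^\circ$. Thus $A^\circ\subseteq J(0,b)\subseteq U$, and scaling by $P$ gives $U=A_{\ge0}$.
\end{proof}

\begin{lemma}\label{lem:perron}
Let $P=\gen\lambda$ with $\lambda>1$, and suppose that $A_{\ge0}$ is generated as a monoid by $PS$, for a finite set $S\subseteq A_{>0}$. Then $\lambda$ is a Perron number and $A$ is finitely generated of rank one.
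\end{lemma}

\begin{proof}
An element $a\in A$ with $0<a<\min S$ is a sum $\sum\lambda^{k_i}s_i$ with $s_i\in S$ and all $k_i<0$. Since $A$ is dense, every positive element of $A$ is a sum of such small elements. So $S$ generates $A$ over $\Z[\lambda^{-1}]$. As $\lambda A\subseteq A$, the number $\lambda$ is integral over $\Z[\lambda^{-1}]$, and hence over $\Z$.

Put $K=\Q(\lambda)$. Let $\ell\colon KA\to K$ be a non-zero $K$-linear map, let $\sigma\colon K\to\mathbb C$ be an embedding with $|\sigma\lambda|\ge\lambda$, and put $\varphi=\sigma\ell$. Let $C=\max_{s\in S}|\varphi(s)|/s$. For small $a$ as above,
\[
|\varphi(a)|\le\sum|\sigma\lambda|^{k_i}|\varphi(s_i)|\le C\sum\lambda^{k_i}s_i=Ca.
\]
So $\varphi|_A$ extends to a continuous homomorphism $\R\to\mathbb C$, and $\varphi(a)=\kappa a$ on $A$ for some $\kappa\ne0$. This forces $\sigma\lambda=\lambda$, so $\lambda$ is Perron. Taking $\sigma$ to be the inclusion shows that $\ell$ is injective, so $A$ has rank one.
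\end{proof}

\section{Path complexes and the proof of Theorem B}\label{sec:paths}

The remaining implication of Theorem~B does not need $P$ to be cyclic.

\begin{theorem}\label{thm:Finfty}
Suppose that $P$ is finitely generated and contains a Perron number $\lambda$ such that $A$ is a finitely generated $\Z[\lambda^{\pm1}]$-module of rank one. Then every $G[a,b]$ is of type $\F_\infty$.
\end{theorem}

We first work with slopes in $P_1=\gen\mu$, for a suitable power $\mu$ of $\lambda$, and write $G_1[a,b]$ and $\Gamma_1$ for the corresponding groups. We find finitely many ways to subdivide intervals that suffice to build a contractible complex, in the spirit of Stein \cite{Stein}. The quotient complexes together form a semigroup, and we use this structure to cut them down to finitely many cells in each dimension. At the end we enlarge $P_1$ to $P$.

\subsection{Subdivisions}

The first lemma is a variant of Lind's realization of Perron numbers by positive matrices \cite{Lind}.

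\begin{lemma}\label{lem:lind}
There are a power $\mu>1$ of $\lambda$ and $\Q$-linearly independent $e_1,\dots,e_d\in A_{>0}$ such that each $\mu e_i$ is a combination of $e_1,\dots,e_d$ with positive integer coefficients, and $A_{\ge0}=\bigcup_{j\in\Z}\mu^jC$, where $C=\sum\N_0e_i$. The group $A/(\mu-1)A$ is finite.
\end{lemma}

\begin{proof}
Let $L$ be the $\Z[\lambda]$-span of a finite generating set of $A$. Then $L\cong\Z^d$ with $d=\deg\lambda$, and $A=\bigcup_k\lambda^{-k}L$. Let $T$ be multiplication by $\lambda$ on $L\otimes\R$, and let $\epsilon\colon L\otimes\R\to\R$ extend the inclusion of $L$. Since $\lambda$ is Perron, there is an eigenvector $v$ with $\epsilon(v)=1$ and $\lambda^{-k}T^kx\to\epsilon(x)v$ for all $x$. The smallest rational subspace containing $v$ is $T$-invariant, so by the rank one hypothesis it is everything.

Choose a rational simplicial cone that has $v$ in its interior and on which $\epsilon$ is positive away from $0$. Subdivide it into cones spanned by bases of $L$ \cite[Section~2.6]{Fulton}. Then $v$ lies in the interior of one of these, spanned by $e_1,\dots,e_d$ say. For every positive $x\in L$, the vector $T^kx$ lies in this interior for all large $k$. So $\mu=\lambda^k$ works for large $k$. Finally $A/(\mu-1)A$ is a quotient of the finite group $L/(\mu-1)L$.
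\end{proof}

Write $x\le_jy$ if $y-x\in\mu^jC$. For $j\ge k$, the relation $x\le_jy$ implies $x\le_ky$. Let $(c,c')_j$ be the order complex of $\{x\mid c<_jx<_jc'\}$. Put $\mathbf 1=e_1+\dots+e_d$ and $B=\{u\in C\mid u\le_0\mu\mathbf 1\}$. Call $u\in C$ \emph{thick} if one of its coordinates is at least $2$. We will use two facts.
\begin{enumerate}
\item[(a)] If $u\in C$ is not thick, then $u\in B$ and $\mu u\in B$.
\item[(b)] If $u=\mu^{-j}(c'-c)\in C$ is thick, then $(c,c')_j\cong(0,u)_0$ is contractible.
\end{enumerate}
Fact (a) holds since $u\le_0\mathbf 1\le_0\mu\mathbf 1$. For (b) use the contraction $x\ge_0x\wedge\mathbf 1\le_0u\wedge\mathbf 1$, where $\wedge$ is the coordinatewise minimum.

Let $\Delta$ consist of the finite non-empty sets $\sigma\subseteq A$ that, for some $j$, are $\le_j$-chains with $\max\sigma-\min\sigma\in\mu^jB$. This is a $\Gamma_1$-invariant simplicial complex with finitely many orbits of simplices.

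\begin{definition}[Path complex]
For $a<b$ in $A$, let $\Omega(a,b)$ be the following cube complex. It has a cube $[E,E']$ for each pair of finite sets $\{a,b\}\subseteq E\subseteq E'\subseteq A\cap[a,b]$ such that $E'\cap[c,c']\in\Delta$ for all consecutive $c<c'$ in $E$. The vertices of this cube are the sets between $E$ and $E'$.
\end{definition}

\begin{lemma}\label{lem:omega}
Every $\Omega(a,b)$ is contractible.
\end{lemma}

\begin{proof}
Let $\Omega_k$ be the subcomplex of cubes $[E,E']$ for which $E'$ is a $\le_k$-chain. These subcomplexes exhaust $\Omega(a,b)$ as $k\to-\infty$, so it suffices to show that $\Omega_k$ is contractible when $a<_kb$. Let $\Omega'_k\supseteq\Omega_k$ be defined in the same way, but without the condition involving $\Delta$. It is a finite union of cubes $[\{a,b\},E']$, and it contracts linearly to the vertex $\{a,b\}$.

Build both complexes by running through the $\le_k$-chains $E$ from $a$ to $b$ in order of decreasing size, adding at each step all cubes of the form $[E,E']$. We check that each step keeps the inclusion a homotopy equivalence. In $\Omega'_k$ the step attaches a cone on the join $J'$ of the complexes $(c,c')_k$, where $c<c'$ runs over consecutive points of $E$.

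If some $\{c,c'\}$ is not in $\Delta$, then nothing is added to $\Omega_k$. In this case $\mu^{-k}(c'-c)\notin B$, so $J'$ is contractible by (a) and (b).

Otherwise, for each pair $c<c'$ let $j$ be least with $c'-c\in\mu^jB$. A set with minimum $c$ and maximum $c'$ lies in $\Delta$ exactly when it is a $\le_j$-chain. So the step attaches to $\Omega_k$ a cone on the join $J\subseteq J'$ of the complexes $(c,c')_{\max(j,k)}$. If $j\le k$, this factor equals $(c,c')_k$. If $j>k$, then by minimality neither $\mu^{1-j}(c'-c)$ nor $\mu^{-k}(c'-c)$ lies in $B$. By (a) and (b), both $(c,c')_j$ and $(c,c')_k$ are then contractible. Hence $J\to J'$ is a homotopy equivalence, and the gluing lemma completes the step.
\end{proof}

\subsection{A classifying space}

Fix $b\in A_{>0}$. A \emph{chart} is an $(A,P_1)$-map $f$ with domain $[0,b]$. For each chart take a copy $\Omega_f$ of $\Omega(f(0),f(b))$, and denote its cube $[fE,fE']$ by $(f,E,E')$. Let $X_b$ be the union of the $\Omega_f$, where $(f,E,E')$ is identified with $(f',E,E')$ whenever all breakpoints of $f'f^{-1}$ lie in $fE$. This makes sense because $\Delta$ is $\Gamma_1$-invariant, and it is compatible with passing to faces.

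\begin{lemma}\label{lem:X}
The complex $X_b$ is contractible, and $g(f,E,E')=(fg^{-1},gE,gE')$ defines an action of $G_1[0,b]$ that is free on the set of cubes.
\end{lemma}

\begin{proof}
An intersection $\Omega_{f_1}\cap\dots\cap\Omega_{f_r}$ consists of the cubes $(f_1,E,E')$ such that $f_1E$ contains the breakpoints of all $f_if_1^{-1}$. It is therefore a product of path complexes, one for each interval that these points cut out. By Lemma~\ref{lem:omega} all such intersections are contractible, so $X_b$ is contractible by the nerve lemma. If $g$ fixes $(f,E,E')$, then $fgf^{-1}$ fixes $fE$ pointwise and is affine in between, so $g=1$.
\end{proof}

Call a $\Gamma_1$-orbit of positive-dimensional simplices of $\Delta$ a \emph{letter}. A cube $(f,E,E')$ spells a word, whose letters are the orbits of $f(E'\cap[c,c'])$ for consecutive $c<c'$ in $E$. Two cubes of $X_b$ lie in the same orbit if and only if they spell the same word. By Citation~\ref{cit:BS}(1), a word occurs in $X_b$ if and only if the lengths of its intervals add up to $b$ modulo $(\mu-1)A$.

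Let $M$ be the disjoint union of the classifying spaces $X_b/G_1[0,b]$, with one $b$ from each of the finitely many classes modulo $(\mu-1)A$. Then $M$ has one cell for each non-empty word. The faces of a cell are obtained by altering one letter, either omitting an interior point of its simplex or splitting the simplex at that point. So concatenation makes $M$ into a semigroup of the following kind.

\begin{definition}
A \emph{word complex} is a CW complex with an associative multiplication and a finite set of cells, called letters, such that the cells correspond bijectively to the non-empty words in the letters, and the characteristic map of a word is the product of the characteristic maps of its letters.
\end{definition}

We say that a space has \emph{finite type} if it is homotopy equivalent to a CW complex with finite skeleta. The next lemma is a higher-dimensional analog of a theorem of Guba and Sapir on diagram groups \cite[Theorem~9.3]{GS}.

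\begin{lemma}\label{lem:words}
A word complex $M$ with finitely many components has finite type.
\end{lemma}

\begin{proof}
Vertices are words in the $0$-dimensional letters. Choose $q$ such that every component has a vertex of length less than $q$. For each vertex $v$ of length $q$ choose an edge path $\gamma_v$ to a shorter vertex. Adjoin a $1$-dimensional letter $r_v$ with the same endpoints as $\gamma_v$, and a $2$-dimensional letter with boundary $r_v\gamma_v^{-1}$. This gives a word complex $M'$. Pushing each new disk onto the arc that maps to $\gamma_v$, in all letters of a word at once, is a deformation retraction of $M'$ onto $M$.

Let $R\subseteq M'$ be the subcomplex of words in the $0$-dimensional letters and the $r_v$. Each of its cubes has a unique longest vertex, and we filter $R$ by the length of that vertex. The cubes with a given longest vertex, of length $n$, correspond to the sets of pairwise disjoint blocks of $q$ consecutive positions among $n$. These sets form a finite simplicial complex $K_n$, which is $(\lfloor\frac{n-q}{2q-1}\rfloor-1)$-connected by \cite[Lemma~4.2]{Zar}. The $n$th stage of the filtration attaches finitely many cones along maps from $K_n$. Up to homotopy this attaches finitely many cells, whose least dimension tends to infinity with $n$. So $R$ has finite type. The same is true of the powers of $R_+$, the union of $R$ and an isolated point for the empty word.

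Define the weight of a word in $M'$ to be the total dimension of its letters outside $R$. These letters all have positive dimension, so for each $n$ there are only finitely many sequences $l_1,\dots,l_k$ of them with total dimension $n$. The boundary of a letter consists of words of smaller dimension. So the subcomplex of weight at most $n$ arises from that of weight at most $n-1$ by attaching, for each such sequence, the space $R_+^{k+1}\times D^n$ of words $\rho_0l_1\rho_1\cdots l_k\rho_k$ along $R_+^{k+1}\times\partial D^n$. Up to homotopy this attaches finitely many cells in each dimension, and none in dimension less than $n$. Hence $M'$ has finite type.
\end{proof}

\subsection{Enlarging the slope group}

Lemmas~\ref{lem:X} and~\ref{lem:words} show that every $G_1[a,b]$ is of type $\F_\infty$. To pass to $P$ we use a version of the germ complex of Belk, Hyde and Matucci \cite{BHM}.

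\begin{proof}[Proof of Theorem~\ref{thm:Finfty}]
The group $Q=P/P_1$ is finitely generated abelian. Let $Z$ be a contractible free $Q$-complex with one orbit of vertices and finitely many orbits of cells in each dimension. Choose a representative in each orbit of cells, and let $o$ be the chosen vertex. For $c\in A_{>0}$ let $W_c$ be the complex of families $(z_x)_{x\in A\cap[0,c)}$ in $Z$ with $z_x=o$ for all but finitely many $x$. It is a directed union of finite powers of $Z$, so it is contractible.

For an $(A,P)$-map $f\colon[0,c]\to[0,c']$ let $j_f(x)\in Q$ be the class of $f'(x+)/f'(x-)$, where $f'(0-)=1$. By the chain rule, $(fz)_{f(x)}=j_f(x)z_x$ defines isomorphisms $W_c\to W_{c'}$ that respect composition. In particular $G[0,b]$ acts on $W_b$.

Every finitely supported function $A\cap[0,b)\to Q$ is $j_f$ for some $f$. So each cell of $W_b$ is carried by some $f$ to a \emph{normal} cell of some $W_c$, meaning one whose factors are all chosen representatives. A normal $k$-cell has at most $k$ factors other than $o$, and their positions cut $[0,c]$ into at most $k+1$ intervals. An element $g\in G[0,c]$ stabilizes this cell exactly when it fixes these positions and $j_g$ is trivial. So the stabilizer fixes the cell pointwise, and it is the product of the groups $G_1$ of these intervals, which is of type $\F_\infty$.

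Two normal cells are related by an $(A,P_1)$-map if they have the same factors at corresponding endpoints of these intervals, and corresponding intervals have congruent lengths modulo $(\mu-1)A$. Hence $G[0,b]$ has finitely many orbits of $k$-cells in $W_b$ for each $k$. By \cite[Theorem~7.3.1]{Geo} it is of type $\F_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
After a translation, $I=[0,b]$. Proposition~\ref{prop:cone} and Lemma~\ref{lem:perron} show that (1) implies (3). Theorem~\ref{thm:Finfty} shows that (3) implies (2), and (2) trivially implies (1).
\end{proof}

\section{Dependent characters and the half-line}\label{sec:examples}

We end with two examples in which the conclusion of Theorem~A fails.

\begin{proposition}\label{prop:dependent}
There is an irreducible group $G\le\PL[0,1]$ of type $\F_\infty$ with a character $\psi$ outside the span of $\chi_0$ and $\chi_1$ such that $[\psi]\notin\Sigma^1(G)$.
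\end{proposition}

\begin{proof}
Let $G$ consist of those $g\in G([0,1];\Z[1/6],\gen{2,3})$ whose slopes all have the same $3$-adic valuation, and let $\psi(g)$ be this valuation. The kernel of $\psi$ is the strictly increasing union of the groups $H_k=G([0,1];3^{-k}\Z[1/2],\gen2)$ for $k\ge0$, and $H_0=F_2$. Take a $(\Z[1/2],\gen2)$-map $f\colon[0,1]\to[0,3]$ and put $t=f/3$. Then $\psi(t)=-1$ and $tH_kt^{-1}=H_{k+1}$. So $G$ is an ascending HNN-extension of $F_2$, and it is irreducible and of type $\F_\infty$. As $\ker\psi$ is not finitely generated, one of $[\pm\psi]$ lies outside $\Sigma^1(G)$. Finally $\psi$ vanishes on $F_2$, whereas no non-trivial combination of $\chi_0$ and $\chi_1$ does.
\end{proof}

The second example uses products of trees, as Bux \cite{Bux} does for solvable arithmetic groups. Elements of $G([0,\infty);A,P)$ have finitely many breakpoints, so they are affine near $\infty$.

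\begin{proposition}\label{prop:halfline}
Let $p_1,\dots,p_k$ be the first $k$ primes, $P=\gen{p_1,\dots,p_k}$ and $A=\Z[1/p_1\cdots p_k]$. Then $G=G([0,\infty);A,P)$ is of type $\F_\infty$, and $\Sigma^{j-1}(G)\ne\Sigma^j(G)$ for $2\le j\le k$.
\end{proposition}

\begin{proof}
Since $2\in P$ we have $A_0=A$, so taking germs at $\infty$ gives a surjection $G\to\Gamma$. Let $T_i$ be the tree whose vertices are the balls $x+p_i^r\Z_{p_i}$ in $\Q_{p_i}$, with height $\beta_i=r$. Each vertex has one lower neighbor and $p_i$ higher ones. The group $\Gamma$ acts on $T_1\times\dots\times T_k$, transitively on vertices by the Chinese remainder theorem. The stabilizer of a cube equals that of its highest vertex, and is generated by a translation $x\mapsto x+c$ with $c>0$.

Lift this translation to $\tau\in G$, agreeing with it on $[y,\infty)$ for some $y\in A_{>0}$. The stabilizer in $G$ is generated by $\tau$ and the elements of bounded support, so it is an ascending HNN-extension of $G[0,y]$. It is therefore of type $\F_\infty$ by Theorem~\ref{thm:Finfty}. Hence so is $G$, and we may use this action in Definition~\ref{def:sigma}.

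Let $\psi_j(g)$ be the sum of the valuations at $p_1,\dots,p_j$ of the slope of $g$ at $\infty$. A height function for $\psi_j$ is $h=\beta_1+\dots+\beta_j$. The remaining trees are contractible factors of every superlevel set, so we work in $X=T_1\times\dots\times T_j$. Each ascending link in $X$ is a join of $j$ non-empty sets, and is thus $(j-2)$-connected. By the Morse lemma \cite{BB}, all $X^{r\le h}$ are $(j-2)$-connected, so $[\psi_j]\in\Sigma^{j-1}(G)$.

Given $s\le0$, choose a vertex $x=(x_1,\dots,x_j)$ with $h(x)<s$. In each $T_i$ choose a segment that ascends from $x_i$ for $|h(x)|$ steps in two different directions. The product of these segments is a $j$-disk whose boundary lies in $X^{0\le h}$. Since $X$ is contractible and $j$-dimensional, this disk is the only $j$-chain with that boundary, and it contains $x$. So the boundary is non-trivial in $H_{j-1}(X^{s\le h})$, and $[\psi_j]\notin\Sigma^j(G)$.
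\end{proof}

\begin{thebibliography}{99}

\bibitem{BHM} J.~Belk, J.~Hyde and F.~Matucci, \emph{Finite germ extensions}, arXiv:2407.03149.

\bibitem{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem{BGK} R.~Bieri, R.~Geoghegan and D.~H.~Kochloukova, \emph{The Sigma invariants of Thompson's group $F$}, Groups Geom. Dyn. \textbf{4} (2010).

\bibitem{BNS} R.~Bieri, W.~D.~Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987).

\bibitem{BR} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. \textbf{63} (1988).

\bibitem{BS} R.~Bieri and R.~Strebel, \emph{On groups of PL-homeomorphisms of the real line}, Math. Surveys Monogr. 215, Amer. Math. Soc., 2016.

\bibitem{Brown} K.~S.~Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987).

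\bibitem{BF} J.~Burillo and M.~Felipe, \emph{Finite generation for the group $F(\frac32)$}, arXiv:2409.09195.

\bibitem{Bux} K.-U.~Bux, \emph{Finiteness properties of soluble arithmetic groups over global function fields}, Geom. Topol. \textbf{8} (2004).

\bibitem{Cle95} S.~Cleary, \emph{Groups of piecewise-linear homeomorphisms with irrational slopes}, Rocky Mountain J. Math. \textbf{25} (1995).

\bibitem{Cle00} S.~Cleary, \emph{Regular subdivision in $\Z[\frac{1+\sqrt5}{2}]$}, Illinois J. Math. \textbf{44} (2000).

\bibitem{Fisher} S.~P.~Fisher, \emph{Improved algebraic fibrings}, Compos. Math. \textbf{160} (2024).

\bibitem{FFL} F.~Fournier-Facio and Y.~Lodha, \emph{Second bounded cohomology of groups acting on $1$-manifolds and applications to spectrum problems}, arXiv:2111.07931.

\bibitem{Fulton} W.~Fulton, \emph{Introduction to toric varieties}, Princeton Univ. Press, 1993.

\bibitem{Geo} R.~Geoghegan, \emph{Topological methods in group theory}, Grad. Texts in Math. 243, Springer, 2008.

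\bibitem{Golan} G.~Golan, \emph{Finiteness properties of closed subgroups of Thompson's group $F$}, arXiv:2609.14702.

\bibitem{GS} V.~S.~Guba and M.~V.~Sapir, \emph{Diagram groups and directed $2$-complexes: homotopy and homology}, J. Pure Appl. Algebra \textbf{205} (2006).

\bibitem{Koch02} D.~H.~Kochloukova, \emph{Subgroups of constructible nilpotent-by-abelian groups and a generalization of a result of Bieri, Neumann and Strebel}, J. Group Theory \textbf{5} (2002).

\bibitem{Koch12} D.~H.~Kochloukova, \emph{On the $\Sigma^2$-invariants of the generalised R.~Thompson groups of type $F$}, J. Algebra \textbf{371} (2012).

\bibitem{Lind} D.~A.~Lind, \emph{The entropies of topological Markov shifts and a related class of algebraic integers}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem{MMV} J.~Meier, H.~Meinert and L.~VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. \textbf{73} (1998).

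\bibitem{Mol} L.~Molyneux, \emph{Tree pairs for algebraic Bieri--Strebel groups}, arXiv:2602.08748.

\bibitem{MNS} L.~Molyneux, B.~Nucinkis and Y.~Santos Rego, \emph{The Sigma invariants for the golden mean Thompson group}, arXiv:2309.12213.

\bibitem{Renz} B.~Renz, \emph{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, Dissertation, Frankfurt am Main, 1988.

\bibitem{Sik} J.-C.~Sikorav, \emph{Homologie de Novikov associ\'ee \`a une classe de cohomologie r\'eelle de degr\'e un}, Th\`ese, Orsay, 1987.

\bibitem{SZ} R.~Spahn and M.~C.~B.~Zaremsky, \emph{The BNSR-invariants of the Stein group $F_{2,3}$}, J. Group Theory \textbf{24} (2021).

\bibitem{Stein} M.~Stein, \emph{Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. \textbf{332} (1992).

\bibitem{Zar} M.~C.~B.~Zaremsky, \emph{On the $\Sigma$-invariants of generalized Thompson groups and Houghton groups}, arXiv:1502.02620.

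\end{thebibliography}

\end{document}
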